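\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\KK}{\mathcal K}
\newcommand{\EE}{\mathcal E}
\newcommand{\Tr}{\operatorname{Tr}}

\begin{document}

\title[Energy bounds for boundary states]{Energy bounds for boundary states and the infrared limit of boundary flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be an exponentially energy-bounded unitary full vertex operator algebra. We consider unitary boundary conditions for $F$ with discrete spectrum, without assuming conformal invariance at the boundary. We prove that their boundary states satisfy an energy bound whose constants depend on $F$ only. It follows that the boundary entropy is bounded below, uniformly in the boundary condition and in the temperature. It also follows that every boundary renormalization group flow approaches a compact connected set of conformal boundary conditions in the infrared. This answers two questions of Friedan and Konechny. As an application, in a modular invariant theory every real scalar primary field of dimension $0<\Delta<\frac12$ gives rise to a conformal defect with $g<1$.
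\end{abstract}

\maketitle

\section{Introduction}

An energy bound controls a quantum field by a function of the Hamiltonian. Such estimates turn formal fields into operators, and they supply the compactness needed to take limits of quantum field theories. For unitary vertex operator algebras they were studied systematically in \cite{CKLW18}. Carpi and Tomassini \cite{CT23} showed that they pass from a sufficiently large subalgebra to an extension. More recently, every simple unitary strongly rational vertex operator algebra was shown to generate a conformal net \cite{OAI26}. Henriques and Tener \cite{HT26} proved that a unitary vertex operator algebra comes from a net exactly when its annuli with a point insertion act boundedly, and that it is then energy-bounded.

These results concern one extension at a time. Here we look for bounds that are uniform over all the ways of extending a given theory to a boundary. Conformal boundary conditions are closely related to non-local extensions of the chiral theory \cite{LR04}. Apart from a few cases, those that preserve only the Virasoro algebra are not classified, even when the bulk theory is rational. We also allow boundary conditions that are not conformal. Such a boundary condition is described by a family of boundary states $B_a$, one for each circumference $a$ of the boundary circle. The map $a\mapsto B_a$ is a renormalization group flow, and $1/a$ is the temperature.

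The basic quantity along the flow is the boundary entropy
\[
S(a)=\Big(1-a\frac{d}{da}\Big)\log g(a),\qquad g(a)=|(B_a|\Omega)|,
\]
introduced by Affleck and Ludwig \cite{AL91}. Friedan and Konechny \cite{FK04} showed that it decreases along the flow; see also \cite{CLT16,CKR22}. Monotonicity alone does not say that the flow ends anywhere. In \cite{FK06} they therefore asked two questions. Is $S(a)$ always bounded below as $a\to\infty$? Does the boundary always become conformal in this limit? Even for conformal boundary conditions, the general lower bound of \cite{FKS12} needs the smallest nonzero bulk dimension to exceed $(c-1)/12$. Numerical bounds for given bulk spectra are studied in \cite{CMW23}. We know of no earlier answer to either question for a general bulk theory.

The main results of this paper answer both questions affirmatively, for the theories and boundary conditions defined in Section \ref{sec:full}. We first prove the energy bound
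\[
\|e^{-tH}B_a\|\le M e^{\pi^2c/12t}\,g(a),
\]
where $H$ is the bulk conformal Hamiltonian and $M$ depends on the bulk theory only (Theorem \ref{th:bound}). We deduce that the boundary entropy has a lower bound that depends on the bulk theory only (Theorem \ref{th:entropy}). We then show that, after subtracting the boundary energy, the flow stays in a compact set as $a\to\infty$ and that all its limit points are conformal boundary conditions (Theorem \ref{th:IR}). In particular, a theory that admits any boundary condition admits a conformal one, and one of least entropy (Theorem \ref{th:compact}). Finally, we construct the flows generated by integrating a primary field of dimension less than $\frac12$ along a line, and obtain conformal defects as their limits (Theorem \ref{th:defect}). No rationality is assumed. We prove that the infrared limit point is unique for the diagonal minimal models, but not in general, and we do not give an explicit value for $M$.

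The proof of the energy bound adapts the mechanism of \cite[Lemma 3.5 and Theorem 4.5]{CT23}. Positivity bounds the square of a norm by the first power of a similar norm, and a finiteness property closes the estimate. In our case the finiteness comes from a quantum energy inequality, in the spirit of \cite{FH05}. Positivity of two-point functions on the disc has been combined numerically with the annulus equation in \cite{MR25}. Our proof of monotonicity is a variant of the argument in \cite{FK04}. It needs no boundary stress tensor, and it has a remainder term involving the reflection coefficient of \cite{QRW07}. The exchange of space and time in Proposition \ref{prop:line} is Nelson's symmetry, used as in \cite{GRS72}.

\section{Unitary full vertex operator algebras}
\label{sec:full}

In this section we fix the notation and define boundary conditions. For full vertex operator algebras and their unitarity we refer to \cite{HK07,AMT24}.

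Throughout, $F=\bigoplus_{h,\bar h\ge0}F_{h,\bar h}$ is a unitary full vertex operator algebra. Its scalar product $(\cdot|\cdot)$ is linear in the second variable, and its completion is $\HH$. The conformal vectors $\nu,\bar\nu$ give commuting unitary representations $L_n,\bar L_n$ of the Virasoro algebra, and we assume that they have the same central charge $c>0$. We set
\[
H=L_0+\bar L_0,\qquad P=L_0-\bar L_0 .
\]
The spin $P$ has integer spectrum. We assume that $H$ has compact resolvent and that its kernel is spanned by the vacuum $\Omega$. We write $\Delta_1$ for its smallest nonzero eigenvalue. The PCT operator $\theta$ is an antiunitary involution of $F$ that fixes $\Omega$ and commutes with all $L_n$ and $\bar L_n$. The fields $Y(v,z)$, which depend on both $z$ and $\bar z$, satisfy
\[
Y(v,z)\Omega=e^{zL_{-1}+\bar z\bar L_{-1}}v .
\]
We will use the linear energy bounds $\|L_nu\|\le C(1+|n|)^{3/2}\|(H+1)u\|$, and the same for $\bar L_n$; see \cite[Proposition 3.4]{CT23}.

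It is convenient to work on the cylinder, with coordinate $x=t+is$. We put
\[
v[x]=Y(z^{L_0}\bar z^{\bar L_0}Uv,z),\qquad z=e^{-x}.
\]
Here $U=\exp\sum_{j\geq1}u_j(L_j+\bar L_j)$, with real $u_j$, is the change of coordinate operator of \cite{Zhu96}. It is invertible on $F$ and fixes primary vectors. We have
\begin{equation}\label{eq:adjoint}
v[x]=e^{-tH-isP}v[0]e^{tH+isP},\qquad v[x]^*=v^*[-\bar x],\qquad v^*:=(-1)^P\theta v ,
\end{equation}
where the second identity expresses the invariance of the scalar product. The components of the stress tensor are
\[
T[x]=\nu[x]=\sum_nL_ne^{nx}-\frac c{24},\qquad \bar T[x]=\bar\nu[x]=\sum_n\bar L_ne^{n\bar x}-\frac c{24}.
\]

A \emph{configuration} $X$ is a finite, possibly empty, set of pairs $(v_j,x_j)$ with $v_j\in F$ and with distinct points $x_j=t_j+is_j$. If $0<t_1<\dots<t_n<W$ we set
\[
A_W(X)=v_1[x_1]\cdots v_n[x_n]\,e^{-WH}.
\]

\begin{defin}\label{def:exp}
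We say that $F$ is \emph{exponentially energy-bounded} if the following hold. For all $v\in F$ and $\epsilon>0$ the form $e^{-\epsilon H}v[0]e^{-\epsilon H}$ is bounded. Moreover, $A_W(X)$ extends to a norm continuous function of the points $x_j$, on all configurations in the cylinder $\{0<t<W\}/2\pi i\ZZ$.
\end{defin}

This is a strengthened form, for full theories, of \cite[Definition 3.16]{CT23}. For a cylinder of circumference $a$ we write $\kappa=2\pi/a$ and
\[
A^a_W(\{(v_j,x_j)\})=A_{\kappa W}(\{(\kappa^Hv_j,\kappa x_j)\}).
\]

\begin{defin}\label{def:modular}
We say that $F$ is \emph{modular invariant} if the following hold. The operators $e^{-\epsilon H}v[0]e^{-\epsilon H}$, $v\in F$, $\epsilon>0$, are Hilbert--Schmidt. The \emph{torus functions}
\[
\mathcal T_{a,b}(X)=e^{\pi cb/6a}\Tr A^a_b(X)
\]
extend continuously to all configurations in $\CC/(b\ZZ+ia\ZZ)$. Finally, they are invariant under rotation by a right angle:
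\[
\mathcal T_{a,b}(\{(v_j,x_j)\})=\mathcal T_{b,a}(\{(i^{-P}v_j,-ix_j)\}).
\]
\end{defin}

\begin{prop}\label{prop:modular}
If $F$ is modular invariant, then $A_W(X)$ extends continuously to all configurations in the Hilbert--Schmidt norm $\|\cdot\|_2$. In particular, $F$ is exponentially energy-bounded.
\end{prop}

\begin{proof}
Suppose that the $t_j$ are distinct in each of $X$ and $X'$. By (\ref{eq:adjoint}), $\Tr(A_W(X')^*A_W(X))$ is a constant times a torus function of height $2W$, evaluated on the union of $X$ and a mirror image of $X'$. It is therefore jointly continuous in $X$ and $X'$, also at configurations in which some $t_j$ coincide. Hence $\|A_W(X)-A_W(X')\|_2\to0$ when $X$ and $X'$ tend to the same configuration.
\end{proof}

\begin{rem}\label{rem:examples}
Let $V$ be a simple unitary strongly rational vertex operator algebra, with irreducible modules $W_i$. Huang and Kong \cite{HK07} constructed the diagonal theory $F=\bigoplus_iW_i\otimes W_i'$. In \cite{HK10} they proved that its genus-one correlation functions converge, extend to the torus and are modular invariant. Its unitarity follows from the unitarity of the modules and the positivity of the fusion forms \cite{Gui19}, and both hold for every such $V$ by \cite{OAI26}. These theories satisfy Definition \ref{def:modular}.
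\end{rem}

From now on $F$ is exponentially energy-bounded. Let $\HH^-$ be the space of all $B\in\prod F_{h,\bar h}$ such that $e^{-tH}B\in\HH$ for every $t>0$. With the norms $\|e^{-tH}B\|$ it is a Fr\'echet space. Its bounded sets are relatively compact, because the operators $e^{-tH}$ are compact.

\begin{defin}\label{def:bc}
Let $(B_a)_{a>0}$ be a family of nonzero vectors in $\HH^-$ with $PB_a=0$, and set
\[
G_{a,W}(X)=e^{\pi cW/6a}(B_a|A^a_W(X)B_a).
\]
We call $(B_a)$ a \emph{boundary condition} if for each $W>0$ there are a Hilbert space $\KK_W$, a self-adjoint operator $K=K_W$ on it, and forms $\Phi(v,t)$ on the span of the eigenvectors of $K$, for $v\in F$ and $0<t<W$, with the following properties.
\begin{enumerate}
\item $\Phi(v,t)$ is linear in $v$, and $\Phi(v,t)^*=\Phi(\theta v,t)$.
\item $e^{-\epsilon K}$ and $e^{-\epsilon K}\Phi(v,t)e^{-\epsilon K}$ are Hilbert--Schmidt for all $\epsilon>0$.
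\item For all $a>0$, $n\ge0$ and $0<s_1<\dots<s_n<a$,
\begin{equation}\label{eq:open}
G_{a,W}(X)=\Tr\big(e^{-s_1K}\Phi(v_1,t_1)e^{-(s_2-s_1)K}\cdots\Phi(v_n,t_n)e^{-(a-s_n)K}\big).
\end{equation}
\end{enumerate}
The boundary condition is \emph{conformal} if $B_a=B$ does not depend on $a$ and
\begin{equation}\label{eq:glue}
(L_n-\bar L_{-n})B=0\qquad\text{for all }n\in\ZZ .
\end{equation}
In that case we call $B$ a \emph{conformal boundary state}.
\end{defin}

Thus $K_W$ is the Hamiltonian on an interval of length $W$, with the given boundary at one end and its mirror image at the other. Equation (\ref{eq:open}) is the usual equality of the closed and the open channel. For a conformal boundary state and $n=0$ it is Cardy's condition \cite{Car89}. We write
\[
Z(a,W)=G_{a,W}(\emptyset)=\Tr e^{-aK_W},\qquad \langle X\rangle_{a,W}=G_{a,W}(X)/Z(a,W).
\]
Inside brackets we write $v[x]$ for $(v,x)$, and a semicolon denotes a truncated two-point function.

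The phases of the $B_a$ are irrelevant. If $(B_a)$ is a boundary condition, then so is $(e^{\varepsilon a}B_a)$ for real $\varepsilon$, with Hamiltonians $K_W-2\varepsilon$. So is $(B_{\Lambda a})$ for $\Lambda>0$, with Hamiltonians $\Lambda K_{\Lambda W}$. We can therefore take $a=2\pi$ in any statement about a single value of $a$.

Finally, let $\vartheta\{(v_j,x_j)\}=\{(\theta v_j,\bar x_j)\}$. By (\ref{eq:open}) and continuity, $G_{a,W}(X\cup\vartheta X')$ is a positive semidefinite kernel on the configurations in the half cylinder $0<s<a/2$. We refer to this as \emph{reflection positivity}.

\section{Energy bounds}
\label{sec:bounds}

In this section we prove estimates for boundary states that are uniform in the boundary condition. We start with a bound on the mean energy.

\begin{prop}\label{prop:qei}
Let $(B_a)$ be a boundary condition and let $\psi=e^{-tH}B_a$ with $t>0$. Then
\[
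(\psi|H\psi)\le\frac c{12}\Big(1+\frac{\pi^2}{t^2}\Big)\|\psi\|^2 .
\]
\end{prop}

\begin{proof}
Take $a=2\pi$ and $W=2t$. Since $PB_a=0$, the one-point function of $T$ is the constant
\[
\tau=\frac{(\psi|H\psi)}{2\|\psi\|^2}-\frac c{24}.
\]
For the same reason $\langle T[x_1]T[x_2]\rangle_{a,W}=\Gamma(x_1-x_2)$, where $\Gamma$ is $2\pi i$-periodic and holomorphic on $\{|\operatorname{Re}x|<W\}\setminus2\pi i\ZZ$. By the Virasoro relations, the coefficients of $e^{nx}$ in the expansions of $\Gamma$ for $\operatorname{Re}x<0$ and for $\operatorname{Re}x>0$ differ by $\frac c{12}n^3+2\tau n$. Hence the singular part of $\Gamma$ at $0$ is
\[
\frac c2\,x^{-4}+2\tau x^{-2}.
\]

The form $\Phi(\nu,W/2)$ is Hermitian. So (\ref{eq:open}) gives $\Gamma(is)=\int e^{-s\omega}d\rho(\omega)$ for $0<s<2\pi$, with a positive measure $\rho$. By analytic continuation, $\Gamma(x)=\int e^{i\omega x}d\rho(\omega)$ for $0<\operatorname{Im}x<2\pi$. For $|u|<W$ and $0<\epsilon<\pi$, periodicity now gives
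\[
-i\frac d{du}\big(\Gamma(u+i\epsilon)-\Gamma(u-i\epsilon)\big)=\int\omega\big(e^{-\epsilon\omega}-e^{-(2\pi-\epsilon)\omega}\big)e^{i\omega u}\,d\rho(\omega).
\]
The right hand side is a positive definite function of $u$. As $\epsilon\to0$, the left hand side tends to the distribution $2\pi(\frac c{12}\delta''''+2\tau\delta'')$ on $(-W,W)$. Therefore
\[
2\tau\int|f'|^2\le\frac c{12}\int|f''|^2\qquad\text{for all }f\in C_c^\infty(0,W).
\]
By approximation we may take $f(u)=1-\cos(2\pi u/W)$. This gives $2\tau\le\pi^2c/3W^2$, which is the claim.
\end{proof}

\begin{lem}\label{lem:dense}
Fix $x$ with $\operatorname{Re}x>0$. The vectors $v[x]\Omega$, $v\in F$, are dense in $\HH$. If $B\in\HH^-$ is orthogonal to all of them, then $B=0$.
\end{lem}

\begin{proof}
These are the vectors $Y(u,z)\Omega$ with $u\in F$ and $z=e^{-x}$. Let $\psi\in\HH$ be orthogonal to them. The function $z'\mapsto(\psi|Y(u,z')\Omega)$ is real analytic in the unit disc. All its derivatives vanish at $z$, since derivatives amount to applying $L_{-1}$ and $\bar L_{-1}$ to $u$. Its value at $0$ is $(\psi|u)$, so $\psi=0$. The second claim follows from $(B|v[x]\Omega)=(e^{-\epsilon H}B|v[x-\epsilon]\Omega)$.
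\end{proof}

For a configuration $X$ in $\{t>0\}$ we put $\beta_a(X)=(B_a|A^a_W(X)\Omega)$. This does not depend on $W$ once $W$ is large.

\begin{lem}\label{lem:disc}
Let $(B_a)$ be a boundary condition. After multiplying $B_a$ by a phase, $\beta_a(X\cup\vartheta X')$ is a positive semidefinite kernel on the configurations with at most one point in $\{t>0,\ 0<s<a/2\}$. Moreover, $g(a):=(B_a|\Omega)>0$.
\end{lem}

\begin{proof}
Take $a=2\pi$. Let $p$ and $q$ be formal linear combinations of such configurations, contained in $\{t<t_0\}$. Let $q^W$ be the translate of $q$ by $W-t_0$. We write products for unions and extend $\vartheta$ antilinearly. Reflection positivity gives $G_{a,W}(pq^W\,\vartheta(pq^W))\ge0$. As $W\to\infty$, the operator $e^{-(W-2t_0)H}$ tends to the projection onto $\Omega$. Hence
\[
\beta_a(p\,\vartheta p)\;(\Omega|A_{t_0}(q\,\vartheta q)B_a)\ge0 .
\]

The second factor is nonzero for some $q$. Otherwise polarization would give $(\Omega|A_{t_0}(X)B_a)=0$ for all one-point configurations $X$, and then $B_a=0$ by (\ref{eq:adjoint}) and Lemma \ref{lem:dense}. So all the numbers $\beta_a(p\,\vartheta p)$ lie on one half-line, and a change of phase makes them nonnegative.

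The Cauchy--Schwarz inequality, with one configuration empty, gives
\begin{equation}\label{eq:square}
|\beta_a(X)|^2\le g(a)\,\beta_a(X\cup\vartheta X).
\end{equation}
The left hand side is nonzero for some $X$ by Lemma \ref{lem:dense}. Thus $g(a)>0$.
\end{proof}

From now on the phases are chosen so that $g(a)>0$. We write $\langle X\rangle_a=\beta_a(X)/g(a)$.

\begin{theo}\label{th:bound}
There is a constant $M$, depending on $F$ only, such that
\[
\|e^{-tH}B_a\|\le Me^{\pi^2c/12t}\,g(a)
\]
for every boundary condition $(B_a)$ and all $a,t>0$.
\end{theo}

\begin{proof}
Take $a=2\pi$. Let $\mathcal C$ be the set of unit vectors $\psi$ with $(\psi|H\psi)\le\frac c{12}(1+\pi^2)$. It is relatively compact in $\HH$. Put $x=1+i\pi/2$. By Lemma \ref{lem:dense} there are $v_1,\dots,v_N\in F$ such that every $\psi\in\mathcal C$ is within distance $\frac12$ of one of the vectors $\xi_j=v_j[x]\Omega$. Let
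\[
X_j=\{(v_j,x)\},\qquad \eta_j=A_2(X_j\cup\vartheta X_j)\Omega\in\HH .
\]
None of these choices depends on the boundary condition.

By Proposition \ref{prop:qei}, the normalization of $e^{-H}B_a$ lies in $\mathcal C$. So for some $j$ we have $|(e^{-H}B_a|\xi_j)|\ge\frac12\|e^{-H}B_a\|$. We apply (\ref{eq:square}) to the translate of $X_j$ by $1$ and find
\[
\tfrac14\|e^{-H}B_a\|^2\le|(e^{-H}B_a|\xi_j)|^2\le g(a)\,(e^{-H}B_a|\eta_j)\le g(a)\,\|e^{-H}B_a\|\,\|\eta_j\| .
\]
Thus $\|e^{-H}B_a\|\le4g(a)\max_j\|\eta_j\|$. This settles the case $t\ge1$.

For $t<1$ we integrate the inequality
\[
-\frac d{dt}\log\|e^{-tH}B_a\|\le\frac c{12}\Big(1+\frac{\pi^2}{t^2}\Big),
\]
which is Proposition \ref{prop:qei}. We can take $M=4e^{c/12}\max_j\|\eta_j\|$.
\end{proof}

We now give two consequences, which we will use in Section \ref{sec:main}.

\begin{lem}\label{lem:long}
Let $(B_a)$ be a boundary condition. As $W\to\infty$,
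\[
\log Z(a,W)=\frac{\pi cW}{6a}+2\log g(a)+O(e^{-\kappa\Delta_1W}),\qquad
\langle X\rangle_{a,W}=\langle X\rangle_a+O(e^{-\kappa\Delta_1W}),
\]
locally uniformly in $a$ and in the points of $X$. Moreover, $a\mapsto B_a$ is continuous in $\HH^-$.
\end{lem}

\begin{proof}
Theorem \ref{th:bound} gives $\|e^{-tH}B_a-g(a)\Omega\|\le Cg(a)e^{-\Delta_1t}$ for $t\ge1$, with $C$ independent of $a$. Both estimates follow.

By (\ref{eq:open}), $Z(a,W)$ and $\langle v[x]\rangle_{a,W}$ are continuous in $a$. Hence so are their locally uniform limits $g(a)$ and $\langle v[x]\rangle_a$. By Theorem \ref{th:bound}, $B_{a'}$ stays in a compact set as $a'\to a$. By Lemma \ref{lem:dense}, its only possible limit point is $B_a$.
\end{proof}

\begin{prop}\label{prop:limit}
Let $(B^m_a)$, $m\ge1$, be boundary conditions with $0<\inf_mg^m(a)\le\sup_mg^m(a)<\infty$ for each $a$. Then the limits $B_a=\lim_mB^m_a$ along any free ultrafilter exist in $\HH^-$ and form a boundary condition. For each $W$, the ordered eigenvalues of $K^m_W$ converge along the ultrafilter to those of $K_W$.
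\end{prop}

\begin{proof}
The limits exist by Theorem \ref{th:bound}, and they are nonzero. The functions $G^m_{a,W}(X)$ are bounded in $m$ and converge to $G_{a,W}(X)$.

Fix $W$. Let $\mu^m_1\le\mu^m_2\le\cdots$ be the eigenvalues of $K^m_W$, continued by $+\infty$ if there are finitely many. We use the eigenvectors to identify $\KK^m_W$ with a subspace of $\ell^2$. For each $a$ we have
\[
j\,e^{-a\mu^m_j}\le Z^m(a,W)\le C(a).
\]
So the limits $\mu_j\in(-\infty,+\infty]$ exist. Let $\KK_W$ be spanned by the basis vectors with $\mu_j<\infty$, and let $K$ have eigenvalues $\mu_j$. Using the last estimate with $a<\epsilon$, we see that $e^{-\epsilon K^m}\to e^{-\epsilon K}$ in the Hilbert--Schmidt norm.

By (\ref{eq:open}), $\|e^{-\epsilon K^m}\Phi^m(v,t)e^{-\epsilon K^m}\|_2^2$ is a two-point function with $a=4\epsilon$. It is therefore bounded in $m$, and these operators have weak limits for all $\epsilon$. Writing $e^{-\epsilon K^m}$ as a square shows that they converge in the Hilbert--Schmidt norm. The limits have the form $e^{-\epsilon K}\Phi(v,t)e^{-\epsilon K}$, and the three properties in Definition \ref{def:bc} pass to the limit.
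\end{proof}

We end this section with an energy bound for bulk fields placed on a common circle. It is needed only for Theorem \ref{th:defect}.

\begin{prop}\label{prop:line}
Let $F$ be modular invariant and let $\phi=\theta\phi\in F_{h,h}$ be primary, with $\Delta=2h$. For all $a,\epsilon>0$ there is a constant $C$ such that, for all $n$ and all $X=\{(\phi,\epsilon+is_j)\}_{j=1}^n$,
\[
\|A^a_{2\epsilon}(X)\|_2\le C^{n+1}\prod_{j=1}^nd_j^{-\Delta}.
\]
Here $d_j$ is the distance on the circle from $s_j$ to the nearest other point, and $d_1=a$ if $n=1$.
\end{prop}

\begin{proof}
We attach to a cylinder of circumference $\ell$ and height $b$ the operator $e^{\pi cb/6\ell}A^\ell_b(\cdot)$. Torus functions are then traces of products of such operators.

Let $0<\eta\le\ell/4$. Let $N_{\ell,\eta}$ be the self-adjoint operator of the cylinder of circumference $\ell$ and height $2\eta$, with $\phi$ at two opposite points of the middle circle. We claim that
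\begin{equation}\label{eq:pair}
\|N_{\ell,\eta}\|\le C_\phi\,\eta^{-2\Delta}.
\end{equation}
Indeed, $\Tr N_{\ell,\eta}^{2m}$ is a torus function. After a rotation it equals $\Tr(RR_0RR_0)$. Here $R$ and $R_0$ belong to cylinders of circumference $4m\eta$. The first has height $2\eta$ and carries $2m$ equally spaced copies of $\phi$ on its middle circle. The second is empty and has height $\ell/2-2\eta$, so $\|R_0\|\to1$ as $m\to\infty$. A second rotation gives
\[
\Tr R^2=\Tr N_{4\eta,\eta}^{2m}\le(\Tr N_{4\eta,\eta}^2)^m .
\]
The last trace is a four-point function on the square torus of side $4\eta$. By scaling it equals $C_\phi^2\eta^{-4\Delta}$. Hence $\|N_{\ell,\eta}\|^{2m}\le\|R_0\|^2(C_\phi\eta^{-2\Delta})^{2m}$, and (\ref{eq:pair}) follows by letting $m\to\infty$.

Now $\|A^a_{2\epsilon}(X)\|_2^2$ is at most the torus function $\mathcal T_{a,4\epsilon}$ with $\phi$ at the points $\epsilon+is_j$ and $3\epsilon+is_j$. After a rotation, this is the trace of a product of empty cylinders and of translates of the operators $N_{4\epsilon,\eta_j}$, where $\eta_j=\min(d_j/4,\epsilon)$. Since $\sum d_j\le a$, the total height $b$ of the empty cylinders lies between $a/2$ and $a$. H\"older's inequality for Schatten norms bounds the trace by $\mathcal T_{4\epsilon,b}(\emptyset)\prod_j\|N_{4\epsilon,\eta_j}\|$. The claim follows from (\ref{eq:pair}).
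\end{proof}

\section{Main results}
\label{sec:main}

In this section we study the limit $a\to\infty$. We measure the failure of conformal invariance by the reflection coefficient
\[
r(a)=\frac2c\,\frac{(B_a|L_{-2}\bar L_{-2}\Omega)}{g(a)},
\]
cf.\ \cite{QRW07}. It is continuous in $a$ by Lemma \ref{lem:long}. We will average two-point functions against the weight
\[
w(s)=8\sin^4(s/2)=3-4\cos s+\cos2s .
\]
This weight is nonnegative, contains only the modes $|n|\le2$, and vanishes to fourth order at $s=0$.

\begin{lem}\label{lem:r}
The number $r(a)$ is real and $r(a)\le1$. If $r(a)=1$, then $B_a$ satisfies (\ref{eq:glue}).
\end{lem}

\begin{proof}
Take $a=2\pi$, and write $B=B_a$ and $J=T-\bar T$. From $PB=0$ and the Virasoro relations we get
\[
\langle J[t+is]J[t]\rangle_a=\frac c{16\sin^4(s/2)}-2\sum_{n\ge2}\frac{(B|L_{-n}\bar L_{-n}\Omega)}{g(a)}\,e^{-2nt}\cos ns .
\]
By Lemma \ref{lem:disc} and rotation invariance, this is nonnegative for $0<s<2\pi$. Averaging against $w$ gives
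\begin{equation}\label{eq:JJ}
0\le\frac1{2\pi}\int_0^{2\pi}w(s)\langle J[t+is]J[t]\rangle_a\,ds=\frac c2\big(1-r(a)e^{-4t}\big).
\end{equation}
The first claim follows by letting $t\to0$.

Suppose that $r(a)=1$. Let $v\in F$, $x_0=1-i\pi/2$ and $\xi=v[x_0]\Omega$. For $0<t<1$ put
\[
f_t(s)=g(a)\langle J[t+is]\,v[x_0]\rangle_a=\sum_ne^{ins}\big(B\big|(e^{nt}L_n-e^{-nt}\bar L_{-n})\xi\big).
\]
For $0<s<\pi$, Lemma \ref{lem:disc} gives $|f_t(s)|^2\le C\langle J[t+is]J[t-is]\rangle_a$. By (\ref{eq:JJ}), $\int_0^\pi w(2s)|f_t(s)|^2ds\to0$ as $t\to0$.

Since $PB=0$, only the component $\xi_n$ of $\xi$ with spin $n$ contributes to the $n$-th term of $f_t$. This component has energy at least $|n|$, and $\xi\in e^{-H/2}\HH$. For small $\epsilon>0$, the linear energy bounds then give
\[
|(B|L_n\xi)|\le\|e^{-\epsilon H}B\|\,\|e^{\epsilon H}L_n\xi_n\|\le Ce^{-|n|/4},
\]
and the same holds for $\bar L_{-n}$. So $f_t$ converges uniformly to a real analytic function $f_0$. This function vanishes on $(0,\pi)$, and hence everywhere. Thus $(B|(L_n-\bar L_{-n})\xi)=0$ for all $n$ and all $v$. Lemma \ref{lem:dense} gives (\ref{eq:glue}).
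\end{proof}

\begin{prop}\label{prop:g}
For every boundary condition we have, in the sense of distributions,
\[
a^2\frac{d^2}{da^2}\log g(a)\ge\frac c{24}\big(1-r(a)\big)\ge0 .
\]
\end{prop}

\begin{proof}
Let $0<2\delta<W$ and put $L=W-2\delta$. On $\KK_W$ we consider the Hermitian forms
\[
\EE=-\frac1{2\pi}\int_\delta^{W-\delta}\Phi(\nu+\bar\nu,t)\,dt,\qquad \Theta=K-\EE .
\]
The integral makes sense because, by (\ref{eq:open}) and the continuity of two-point functions, $e^{-\epsilon K}\Phi(v,t)e^{-\epsilon K}$ is continuous in $t$ in the Hilbert--Schmidt norm. The form $\Theta$ represents the energy within distance $\delta$ of the ends, but we will not need this interpretation.

Let brackets denote expectations in the state $e^{-aK}/Z$, and let $\Theta_0=\Theta-\langle\Theta\rangle$. For $0<s<a$ define
\[
q(s)=Z^{-1}\Tr\big(e^{-sK}\Theta_0e^{-(a-s)K}\Theta_0\big).
\]
This function is nonnegative, convex, and symmetric about $a/2$. Expanding $\Theta$ gives
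\[
q(s)=\partial_a^2\log Z+2\,\partial_a\langle\EE\rangle+\langle\EE(s);\EE(0)\rangle ,
\]
where the last term is defined like $q(s)$, with $\EE$ in place of $\Theta$. Therefore
\begin{equation}\label{eq:Q}
Q_{\delta,W}(a):=\frac1a\int_0^aw(\kappa s)q(s)\,ds=3\,\partial_a^2\log Z+6\,\partial_a\langle\EE\rangle+I\ \ge\ 3q(a/2)\ge0,
\end{equation}
where $I$ is the average of $\langle\EE(s);\EE(0)\rangle$ against $w(\kappa s)$.

We compute the three terms as $W\to\infty$. Lemma \ref{lem:long} gives the asymptotics of $\log Z$. The one-point function of $T+\bar T$ does not depend on the position, so the same lemma gives $\langle\EE\rangle=\pi cL/6a^2+o(1)$.

To compute $I$, first take $a=2\pi$ and write $B=B_a$. The two-point functions of $T$ and $\bar T$ are $O(|x_1-x_2|^{-4})$ near coinciding points. So they become bounded after multiplication by $w$, and we may integrate over $s$ first. Put $\ell_n=L_n+\bar L_{-n}$, and let $w_0=3$, $w_{\pm1}=-2$, $w_{\pm2}=\frac12$ be the Fourier coefficients of $w$. Then
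\[
I=\frac1{4\pi^2}\int_\delta^{W-\delta}\!\!\int_\delta^{W-\delta}k(t_1,t_2)\,dt_1dt_2 ,
\]
where $k$ is symmetric and, for $t_1<t_2$,
\[
k(t_1,t_2)=\sum_{|n|\le2}w_n\frac{(B|e^{-t_1H}\ell_ne^{-(t_2-t_1)H}\ell_{-n}e^{-(W-t_2)H}B)}{(B|e^{-WH}B)}-3\,\frac{(B|He^{-WH}B)^2}{(B|e^{-WH}B)^2}.
\]

Write $B=g\Omega+B'$ on both sides. The terms that contain $\Omega$ on at least one side vanish unless $n=\pm2$. They are computed from
\[
\ell_{2}\ell_{-2}\Omega=\ell_{-2}\ell_2\Omega=\tfrac c2\Omega+L_{-2}\bar L_{-2}\Omega .
\]
In the term with $B'$ on both sides, the vacuum does not occur in the middle either. Indeed, the middle state has spin $n$, and $\ell_0B'\perp\Omega$. So each of the three exponentials acts on states of energy at least $\Delta_1$. Each $\ell_n$ is a sum of two operators that shift the energy by a fixed amount and satisfy linear energy bounds. Decomposing $B'$ into eigenvectors of $H$ and using the Cauchy--Schwarz inequality, we bound this term by
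\[
Ce^{-\Delta_1L}\|(H+1)e^{-\delta H}B\|^2 .
\]
By Theorem \ref{th:bound} we conclude that
\[
k(t_1,t_2)=\frac c2\Big(e^{-2|t_1-t_2|}+re^{-2(t_1+t_2)}+re^{-2(2W-t_1-t_2)}\Big)+O(e^{-\Delta_1W}),
\]
with an error that is uniform in the boundary condition and locally uniform in $\delta$. We integrate, and we restore $a$ by scaling. This gives
\[
I=\frac{\pi cL}{a^3}-\frac c{4a^2}\big(1-r(a)e^{-4\kappa\delta}\big)+o(1).
\]

All the errors are locally uniform in $a$, so they may be differentiated in the sense of distributions. The terms of (\ref{eq:Q}) that grow with $W$ add up to $\pi c(W-2L+L)/a^3=2\pi c\delta/a^3$. Hence
\begin{equation}\label{eq:Qlimit}
\lim_{\delta\to0}\lim_{W\to\infty}Q_{\delta,W}=6(\log g)''-\frac c{4a^2}(1-r)
\end{equation}
as distributions in $a$. The left hand side is nonnegative, and $r\le1$ by Lemma \ref{lem:r}.
\end{proof}

In particular $\log g$ is convex. We define the \emph{boundary entropy} by $S(a)=\log g(a)-a(\log g)'(a)$, using the right derivative.

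\begin{theo}\label{th:entropy}
Let $F$ be an exponentially energy-bounded unitary full vertex operator algebra. There is a constant $g_0>0$, depending on $F$ only, such that every boundary condition has the following properties.
\begin{enumerate}
\item The boundary energy $\varepsilon=-\lim_{a\to\infty}a^{-1}\log g(a)$ is finite.
\item The function $e^{\varepsilon a}g(a)$ is non-increasing, and its limit $g_\infty$ satisfies $g_\infty\ge g_0$.
\item The entropy $S(a)$ is non-increasing and tends to $\log g_\infty$.
\end{enumerate}
In particular, $S(a)\ge\log g_0$ for all $a$, and every conformal boundary state has $g\ge g_0$.
\end{theo}

\begin{proof}
By convexity, $\varepsilon$ exists in $[-\infty,\infty)$. Let $\mu(W)$ be the lowest eigenvalue of $K_W$. Since $g(a)^2\le Z(a,W)$ for all $a$, we have $\mu(W)\le2\varepsilon$ for all $W$. So $\varepsilon$ is finite.

Taking $W=a$ and using Theorem \ref{th:bound}, we find
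\[
e^{-2\varepsilon a}\le e^{-a\mu(a)}\le Z(a,a)=e^{\pi c/6}\|e^{-\pi H}B_a\|^2\le M^2e^{\pi c/3}g(a)^2 .
\]
Thus $f(a)=\log g(a)+\varepsilon a$ is at least $\log g_0$, where $g_0=M^{-1}e^{-\pi c/6}$. The function $f$ is convex with asymptotic slope $0$, so it is non-increasing. Since it is also bounded below, $af'(a)\to0$. Finally, $S=f-af'$ is non-increasing because $f$ is convex.
\end{proof}

\begin{rem}
The constant $g_0$ cannot be chosen to depend on $c$ only. For the compactified free boson, the Dirichlet boundary state has $g\to0$ as the radius tends to infinity.
\end{rem}

We now come to our second main result. We first identify the stationary flows.

\begin{lem}\label{lem:rigid}
A boundary condition with constant $g(a)$ is conformal.
\end{lem}

\begin{proof}
By Proposition \ref{prop:g} and continuity, $r(a)=1$ for all $a$. So every $B_a$ satisfies (\ref{eq:glue}), by Lemma \ref{lem:r}. It remains to show that $B_a$ does not depend on $a$.

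By (\ref{eq:glue}) we have $(B_a|L_{-n}u)=(B_a|\bar L_nu)$, and similarly with the two Virasoro algebras exchanged. Hence $B_a$ is determined by its scalar products with the primary vectors of spin zero. Fix such a vector $v\in F_{h,h}$ and a number $t_0>0$. We must show that $b(a)=(B_a|v)/g(a)$ is constant.

The relations (\ref{eq:glue}) give the usual formulas of the method of images \cite{Car84}:
\begin{align}
\langle v[t_0]\rangle_a&=b(a)\Big(\frac{\kappa}{2\sinh\kappa t_0}\Big)^{2h},\label{eq:one}\\
\langle T[x];v[t_0]\rangle_a&=\frac{h\kappa^2\sinh^2\kappa t_0}{(\cosh\kappa x-\cosh\kappa t_0)^2}\,\langle v[t_0]\rangle_a ,\label{eq:ward}
\end{align}
and (\ref{eq:ward}) holds for $\bar T$ with $\bar x$ in place of $x$. Indeed, (\ref{eq:one}) follows by expanding $Y(v,z)\Omega$. The left hand side of (\ref{eq:ward}) extends by reflection to a rational function of $e^{\kappa x}$, with double poles at $e^{\pm\kappa t_0}$ and double zeros at $0$ and $\infty$. The leading coefficient at $x=t_0$ then determines it.

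We use the notation of the proof of Proposition \ref{prop:g}. By the Cauchy--Schwarz inequality for Hilbert--Schmidt operators,
\[
\big|Z^{-1}\Tr\big(e^{-aK/2}\Theta_0e^{-aK/2}\Phi(v,t_0)\big)\big|^2\le q(a/2)\,\big\langle v[t_0]\,(\theta v)[t_0+ia/2]\big\rangle_{a,W}.
\]
The last factor is locally bounded in $a$, uniformly for large $W$, by Lemma \ref{lem:long}. By (\ref{eq:Q}) and (\ref{eq:Qlimit}), $q(a/2)$ tends to $0$ in $L^1_{\rm loc}(da)$ when $W\to\infty$ and then $\delta\to0$. Expanding $\Theta_0$, we see that
\begin{equation}\label{eq:vanish}
-\partial_a\langle v[t_0]\rangle_{a,W}+\frac1{2\pi}\int_\delta^{W-\delta}\big\langle(T+\bar T)[t+ia/2];v[t_0]\big\rangle_{a,W}\,dt
\end{equation}
tends to $0$ in the same sense.

For fixed $\delta$, the integrand is $O(e^{-\kappa\Delta_1t})$ uniformly in $W$. To see this, note that $(\Omega|\ell_ne^{-uH}B_a)=0$ for all $n$ and $u>0$. So for $t>t_0$ the vacuum does not propagate between $v$ and the nonconstant part of $T+\bar T$, and Theorem \ref{th:bound} gives the estimate. We can therefore pass to the limit in (\ref{eq:vanish}) by Lemma \ref{lem:long} and dominated convergence. We then use (\ref{eq:ward}) and the integral
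\[
\int_{-\infty}^\infty\frac{\sinh^2u}{(\cosh t+\cosh u)^2}\,dt=2(u\coth u-1).
\]
The result is
\[
\partial_a\langle v[t_0]\rangle_a=\frac{2h}a\big(\kappa t_0\coth\kappa t_0-1\big)\langle v[t_0]\rangle_a
\]
in the sense of distributions. The factor multiplying $b(a)$ in (\ref{eq:one}) satisfies the same equation. Hence $b$ is constant.
\end{proof}

\begin{theo}\label{th:IR}
Let $F$ be an exponentially energy-bounded unitary full vertex operator algebra. Let $(B_a)$ be a boundary condition, normalized so that its boundary energy is zero.
\begin{enumerate}
\item The set $\{B_a:a\ge1\}$ is relatively compact in $\HH^-$.
\item The limit points of $B_a$ as $a\to\infty$ form a nonempty compact connected set of conformal boundary states, all with $g=g_\infty$.
\item If $a_m\to\infty$ and $B_{a_m}\to B$, then $B_{\Lambda a_m}\to B$ for every $\Lambda>0$. Moreover, for every $W>0$ the eigenvalues of $a_mK_{a_mW}$ converge to those of the Hamiltonian of $B$ on the interval of length $W$.
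\end{enumerate}
\end{theo}

\begin{proof}
By Theorem \ref{th:entropy}, $g(a)$ decreases to $g_\infty>0$. So (1) follows from Theorem \ref{th:bound}.

Let $a_m\to\infty$ and $B_{a_m}\to B$. The boundary conditions $B^m_a=B_{a_ma}$ satisfy $g^m(a)\to g_\infty$ for every $a$. By Proposition \ref{prop:limit}, their limit along any free ultrafilter is a boundary condition with constant $g$. By Lemma \ref{lem:rigid} it is conformal. Its value at $a=1$ is $B$, so it equals $B$ for all $a$. In particular it does not depend on the ultrafilter, and neither do its spectra, which are determined by $Z(a,W)$. This proves (3).

The set of limit points is the intersection of the closures of the sets $\{B_a:a\ge n\}$. These closures decrease, and they are compact and connected by (1) and Lemma \ref{lem:long}. This proves (2).
\end{proof}

\begin{theo}\label{th:compact}
Let $F$ be an exponentially energy-bounded unitary full vertex operator algebra. For each $g_1>0$, the conformal boundary states with $g\le g_1$ form a compact subset of $\HH^-$. If $F$ admits any boundary condition, then it admits a conformal one, and $g$ attains a minimum $g_{\min}>0$ on the conformal boundary states. Moreover, every boundary condition satisfies $S(a)\ge\log g_{\min}$ for all $a$.
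\end{theo}

\begin{proof}
The set in question is bounded by Theorem \ref{th:bound}. It is closed by Proposition \ref{prop:limit}, since $g\ge g_0$ and (\ref{eq:glue}) is a closed condition. The other claims follow from Theorems \ref{th:entropy} and \ref{th:IR}.
\end{proof}

When the conformal boundary states form a countable set, the flow converges. Here is the basic case.

\begin{prop}
Let $F$ be the diagonal theory of a unitary Virasoro minimal model. Then every boundary condition with zero boundary energy converges to a conformal boundary state as $a\to\infty$.
\end{prop}

\begin{proof}
A connected countable metric space has at most one point. So it is enough to show that there are countably many conformal boundary states.

Such a state $B$ is determined by the numbers $b_i=(B|v_i)$, where the $v_i=\theta v_i$ are the normalized primary vectors. These numbers are real by Lemma \ref{lem:disc}. Let $\chi_i$ be the characters and $(S_{ij})$ their modular $S$-matrix. Then (\ref{eq:glue}) gives
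\[
Z(a,W)=\sum_ib_i^2\,\chi_i(e^{-4\pi W/a})=\sum_jn_j\,\chi_j(e^{-\pi a/W}),\qquad n_j=\sum_ib_i^2S_{ij}.
\]
The $\chi_j$ have integer coefficients, distinct leading exponents, and leading coefficient $1$. Since $Z=\Tr e^{-aK_W}$, induction on the leading exponent shows that the $n_j$ are integers. As the $S$-matrix is invertible, they determine the $b_i$ up to sign.
\end{proof}

We conclude with a construction of flows to which Theorem \ref{th:IR} applies. Let $\bar F$ be the complex conjugate of $F$. It has fields $\overline{v[x]}$, and its two Virasoro algebras are exchanged. A \emph{defect} for $F$ is a boundary condition for the folded theory $F\otimes\bar F$, which is again exponentially energy-bounded.

We identify $\HH\otimes\bar\HH$ with the Hilbert--Schmidt operators on $\HH$. A boundary state is then a form $D$ on $F$, and $A(X_1)\otimes\overline{A(X_2)}$ acts by $D\mapsto A(X_1)DA(X_2)^*$. The trivial defect is $D=1$, and it has $g=1$.

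Let $\phi$ be as in Proposition \ref{prop:line} and let $\lambda$ be real. Define $D_a$ by
\begin{equation}\label{eq:pin}
e^{-\kappa\epsilon H}D_ae^{-\kappa\epsilon H}=\sum_{n\ge0}\frac{\lambda^n}{n!}\int_{[0,a]^n}A^a_{2\epsilon}\big(\{(\phi,\epsilon+is_j)\}_{j=1}^n\big)\,ds_1\cdots ds_n .
\end{equation}
This is the pinning defect of the physics literature, see e.g.\ \cite{CKM22}.

\begin{theo}\label{th:defect}
Let $F$ be a modular invariant unitary full vertex operator algebra. Let $\phi=\theta\phi\ne0$ be a scalar primary vector of dimension $0<\Delta<\frac12$, and let $\lambda\ne0$ be real. Then (\ref{eq:pin}) converges and defines a defect. After normalization, its limit points as $a\to\infty$ are conformal defects with $0<g<1$. In particular, $F$ has a nontrivial conformal defect.
\end{theo}

\begin{proof}
We have $\prod_jd_j^{-\Delta}\le C^n\prod_je_j^{-2\Delta}$, where the $e_j$ are the gaps between consecutive points. The integral of the last product over ordered points is at most $C^n/\Gamma(n(1-2\Delta))$. By Proposition \ref{prop:line}, (\ref{eq:pin}) therefore converges absolutely in the Hilbert--Schmidt norm, for all $\lambda$. The resulting form does not depend on $\epsilon$, is Hermitian, and commutes with $P$.

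Consider a configuration of vectors $v_j\otimes\bar v_j'$ at points $t_j+is_j$. Unfold it to the configuration $X'$ with $v_j$ at $t_j+is_j$ and $(v_j')^*$ at $-t_j+is_j$. By (\ref{eq:adjoint}), the corresponding function $G_{a,W}$ is
\begin{equation}\label{eq:unfold}
\sum_{n\ge0}\frac{\lambda^n}{n!}\int\mathcal T_{a,2W}(X'\cup Y)\,dY ,
\end{equation}
where $Y$ runs over $n$ copies of $\phi$ on the two circles $t=0$ and $t=W$. The series converges absolutely by Proposition \ref{prop:line}.

We now rotate by a right angle. Suppose that $X'$ lies in $0<s<\sigma$. Attach to $X'\cup Y$ the operator of the rotated cylinder, which has circumference $2W$ and height $\sigma$, with the normalization used in the proof of Proposition \ref{prop:line}. Let $O_\sigma(X')$ be the sum and integral of these operators as in (\ref{eq:unfold}), with $Y$ restricted to $0<s<\sigma$. The squared Hilbert--Schmidt norm of the integrand is the torus function $\mathcal T_{2\sigma,2W}$ of the doubled configuration. By Proposition \ref{prop:line}, the norm itself is at most $C^{n+1}\prod d_j^{-\Delta}$, where $d_j$ now also takes the two ends of the segment into account. This is summable as before.

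So the $O_\sigma(X')$ are Hilbert--Schmidt operators. They multiply under the stacking of cylinders, and (\ref{eq:unfold}) equals $\Tr O_a(X')$. By (\ref{eq:adjoint}), taking the adjoint amounts to reflecting $s$ and applying $\theta$ to the vectors before rotation.

The operators $O_\sigma(\emptyset)$ form a measurable semigroup of positive compact operators. Hence they equal $e^{-\sigma K}$ on the common closure $\KK_W$ of their ranges. An operator $O_{2\epsilon}(X')$ with a single folded insertion at $s=\epsilon$ has factors $O_{\epsilon/2}(\emptyset)$ on both sides. It can thus be written as $e^{-\epsilon K}\Phi(v,t)e^{-\epsilon K}$, with a form $\Phi(v,t)$ that does not depend on $\epsilon$. This gives the three properties in Definition \ref{def:bc}.

By scaling, $(\Omega|D_a\Omega)$ is an entire function of $\lambda a^{1-\Delta}$. The one-point function of $\phi$ in the vacuum is zero, and its two-point function on a circle is positive. Hence
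\[
(\Omega|D_a\Omega)=1+\gamma\lambda^2a^{2-2\Delta}+O(a^{3-3\Delta}),\qquad\gamma>0 .
\]
In particular $\KK_W\ne0$, so that $D_a\ne0$ for every $a$, and $(D_a)$ is a defect. For small $a$ we find
\[
S(a)=(2\Delta-1)\gamma\lambda^2a^{2-2\Delta}+O(a^{3-3\Delta})<0 .
\]
By Theorem \ref{th:entropy}, $0<g_\infty<1$. The conclusion follows from Theorem \ref{th:IR}.
\end{proof}

\begin{rem}
By Remark \ref{rem:examples}, Theorem \ref{th:defect} applies to the diagonal unitary minimal models with $c=1-6/m(m+1)$, where $\phi_{2,2}$ has dimension $3/(2m(m+1))$. It also applies to the diagonal $SU(2)$ models at level $k\ge2$, where the spin $\frac12$ fields have dimension $3/(2k+4)$. For the minimal models with $m\ge4$ the folded theory has central charge greater than $1$, and no classification of its conformal boundary states is known to us. Our argument does not need one.
\end{rem}

\end{document}
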